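\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\def\dive{\operatorname{div}}
\def\tr{\operatorname{tr}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\allowdisplaybreaks

\begin{document}
\title[Optimal regularity for degenerate quasi-linear equations]{Optimal gradient regularity for degenerate quasi-linear equations and the $C^{p'}$ conjecture for large $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B65, 35J92, 35K65, 35K92, 35D40}
\keywords{$C^{p'}$ conjecture; $p$-Poisson equation; normalized $p$-Laplacian; nonhomogeneous degeneracy; optimal regularity.}

\begin{abstract}
The $C^{p'}$ conjecture asserts that, for $p>2$, a function with bounded $p$-Laplacian is locally of class $C^{1,\frac1{p-1}}$. We prove it in every dimension $n$ for all $p\geq Cn(\log n)^{15}$, where $C$ is an absolute constant. The key result is that the gradient of a $p$-harmonic function is then H\"older continuous with exponent $(\log p)^{-15}$, although the ellipticity ratio of the equation is $p-1$. A separate argument covers $2<p\leq2.01$, so in each dimension the conjecture holds outside a compact interval of exponents. As an application we obtain the optimal spatial $C^{1,\frac1{1+q}}$ estimate for
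$$
\partial_tu=[|Du|^q+a(x,t)|Du|^s]\Delta_p^Nu
$$
when $p$ is large and $(\log p)^{15}-1\leq q\leq s$. This includes the parabolic $p$-Laplace equation.
\end{abstract}

\maketitle

\section{Introduction}

For $n\geq2$ we write $B_r(x)$ for an open ball of $\mathbb R^n$, and put $B_r=B_r(0)$ and $Q_r=B_r\times(-r^2,0]$. Our subject is the best H\"older exponent for the spatial gradient of solutions to
\begin{equation}
\label{par}
\partial_tu=[|Du|^q+a(x,t)|Du|^s]\Delta_p^Nu\quad\text{in }Q_1,
\end{equation}
and to the elliptic model behind it, the $p$-Poisson equation
\begin{equation}
\label{ell}
\Delta_pu:=\dive(|Du|^{p-2}Du)=f\in L^\infty .
\end{equation}
Here $p>2$, and $\Delta_p^Nu=\Delta u+(p-2)|Du|^{-2}\langle D^2uDu,Du\rangle$ is the normalized $p$-Laplacian, the operator of tug-of-war games with noise \cite{MPR10,PS08}.

The qualitative theory of \eqref{par} is well developed. Jin-Silvestre \cite{JS17} proved that solutions to $\partial_tu=\Delta_p^Nu$ have H\"older continuous gradients, and Imbert-Jin-Silvestre \cite{IJS19} allowed a factor $|Du|^q$ with $q>-1$. Fang-Zhang \cite{FZ} introduced the nonhomogeneous model \eqref{par} and established its $C^{1,\alpha}$-regularity for positive $a\in C^1$. Source terms are treated in \cite{Att20,BSS25,BSS26}, and the elliptic counterpart in \cite{AR18}. In these works the exponent comes from a weak Harnack inequality and is not identified. Exponents close to $1$ are available for small perturbations of the heat equation; see \cite{Wang26} and the references given there. In the degenerate case, Lee-Lian-Yun-Zhang \cite{LLYZ} showed that solutions to the parabolic $p$-Laplace equation have bounded time derivatives. This ties their optimal spatial regularity to that of \eqref{ell}.

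For \eqref{ell}, interior $C^{1,\alpha}$ estimates with some small $\alpha$ go back to Ural'tseva \cite{Ura68}, DiBenedetto \cite{DiB83} and Tolksdorf \cite{Tol84}. The function $|x|^{p'}$, $p'=\frac p{p-1}$, has constant $p$-Laplacian, so $\alpha\leq\frac1{p-1}$. The $C^{p'}$ conjecture states that this bound is attained: every solution to \eqref{ell} belongs to $C^{1,\frac1{p-1}}_{\rm loc}$. In the plane, Lindgren-Lindqvist \cite{LL17} reached every smaller exponent and Ara\'ujo-Teixeira-Urbano \cite{ATU17} proved the conjecture. Both proofs depend on precise estimates for planar $p$-harmonic functions, which come from quasiregular mappings \cite{BK05,IM89}. For $n\geq3$ the conjecture was verified in \cite{ATU18} for special classes of solutions, such as radial ones. The obstacle in general is to show that $p$-harmonic functions are $C^{1,\alpha}$ for some $\alpha>\frac1{p-1}$. The De Giorgi and Krylov-Safonov theories, applied with ellipticity ratio $p-1$, give exponents far below this threshold.

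In this paper we prove the conjecture in every dimension for all sufficiently large $p$. We are not aware of an earlier result of this kind for any $n\geq3$. In fact we obtain the exponent $(\log p)^{-15}$ for $p$-harmonic functions, which is much larger than $\frac1{p-1}$. This margin also yields the optimal exponent for \eqref{par} in a wide range of $q$. A short perturbative argument settles the conjecture for $p$ near $2$ as well. The remaining compact interval of exponents is not covered by our methods.

The proof for large $p$ has three steps. First, if a solution does not decay at the expected rate around a point, then it is close to an affine function, say $e\cdot x$ with $|e|=1$. This is a quantitative form of the cone argument of Crandall-Evans-Gariepy \cite{CEG01}. One must then show that such a flat solution has no critical point. For planar infinity harmonic functions, a statement of this type is the core of Savin's theorem \cite{Sav05}. In our setting the flatness is only a negative power of $\log p$, which is far too weak for the usual perturbation arguments.

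Second, we control the difference quotients of a flat solution across many scales. Evans-Smart \cite{ES11} discovered that a flat infinity harmonic function nearly satisfies $|Du|^2\leq Du\cdot e$, that is, its gradient lies near the ball with diameter $[0,e]$. We observe that at a maximum point of a suitable two-point function the gradient must lie near the \emph{boundary} of this ball. Using both sides of this constraint, we prove that the largest difference quotient with step $z$ exceeds the largest one with step $2z$ by a small additive error only. This inequality, Lemma \ref{lem-halving}, is the main new ingredient. Its error does not depend on the ellipticity ratio, and it can be iterated about $\log p$ times.

Finally, the iteration brings us to the scale $1/p$. There the weak diffusion orthogonal to $Du$ is already strong enough for the method of Ishii-Lions \cite{IL90}, which turns the bound on difference quotients into a bound on $Du-e$.

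Section \ref{sec-main} contains the statements of the theorems, and Section \ref{sec-lower} collects the lower order estimates. The theorems are proved in Section \ref{sec-grad}. Two proofs are deferred: Section \ref{sec-flat} treats the gradient estimate for flat solutions, and Section \ref{sec-time} the Lipschitz continuity in time.

\section{Main results}
\label{sec-main}

A constant is called absolute if it depends on no parameter, not even on $n$. We set
$$
\alpha_p:=(\log p)^{-15},
$$
and we say that $p$ is large if
\begin{equation}
\label{large}
p\geq p_*\quad\text{and}\quad p\geq n(\log p)^{15},
\end{equation}
where $p_*$ is a sufficiently large absolute constant. Condition \eqref{large} holds for all $p\geq Cn(\log n)^{15}$ with $C$ absolute. Our principal result is the following.

\begin{theorem}
\label{thm1}
Assume either \eqref{large} or $2<p\leq2.01$. Let $u\in W^{1,p}_{\rm loc}(B_1)$ be a bounded weak solution to \eqref{ell} in $B_1$. Then $u\in C^{1,\frac1{p-1}}_{\rm loc}(B_1)$ and
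$$
\|Du\|_{C^{\frac1{p-1}}(B_{1/2})}\leq C(n,p)\Big(\|u\|_{L^\infty(B_1)}+\|f\|_{L^\infty(B_1)}^{\frac1{p-1}}\Big).
$$
\end{theorem}

For large $p$ the divergence structure is not needed, and the degeneracy exponent may be independent of $p$. We therefore work in the following class.

\begin{definition}
Let $q,K\geq0$ and let $\Omega\subset\mathbb R^n$ be open. We write $u\in\mathcal S_q(K,\Omega)$ if $u\in C^1(\Omega)$, $u\in W^{2,m}_{\rm loc}(\{Du\neq0\})$ for all $m<\infty$, and
$$
|Du|^q\,|\Delta_p^Nu|\leq K\quad\text{a.e. in }\{Du\neq0\}.
$$
\end{definition}

The smoothness in this definition is purely qualitative. Weak solutions to \eqref{ell} belong to $\mathcal S_{p-2}(\|f\|_{L^\infty},\Omega)$, by \cite{DiB83,Tol84} and the linear theory. The class is invariant under $u\mapsto-u$ and under the addition of constants. Moreover,
\begin{equation}
\label{scale}
\text{passing from }u\text{ to }M^{-1}u(x_0+r\,\cdot)\text{ replaces }K\text{ by }Kr^{2+q}M^{-1-q}.
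\end{equation}

\begin{theorem}
\label{thm2}
Assume \eqref{large}. Let $q\geq0$ and $\gamma=\min\{\alpha_p,\frac1{1+q}\}$. Every bounded $u\in\mathcal S_q(K,B_1)$ satisfies
\begin{equation}
\label{est}
\|Du\|_{C^\gamma(B_{1/2})}\leq C\Big(\|u\|_{L^\infty(B_1)}+K^{\frac1{1+q}}\Big)
\end{equation}
with $C=C(n,p,q)$. In particular, $p$-harmonic functions are locally of class $C^{1,\alpha_p}$.
\end{theorem}

For the parabolic equation we use the notion of viscosity solution and the assumptions on the coefficient from \cite{FZ}, namely
\begin{equation}
\label{coef}
a\in C^1(Q_1),\qquad 0<a^-\leq a\leq a^+,\qquad |D_{x,t}a|\leq A.
\end{equation}
By the \emph{data} we mean $n,p,q,s,a^-,a^+,A$ and $\|u\|_{L^\infty(Q_1)}$.

\begin{theorem}
\label{thm3}
Assume \eqref{large}, \eqref{coef} and $0<q\leq s$, and put $\gamma=\min\{\alpha_p,\frac1{1+q}\}$. Let $u$ be a bounded viscosity solution to \eqref{par}. Then, for $(x,t),(y,t')\in Q_{1/2}$,
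$$
|u(x,t)-u(x,t')|\leq C|t-t'|
$$
and
$$
|Du(x,t)-Du(y,t')|\leq C\big(|x-y|^\gamma+|t-t'|^{\frac\gamma{1+\gamma}}\big),
$$
where $C$ depends only on the data. If $1+q\geq(\log p)^{15}$, in particular if $q=p-2$, the two exponents are $\frac1{1+q}$ and $\frac1{2+q}$.
\end{theorem}

\begin{remark}
The spatial exponent $\frac1{1+q}$ cannot be increased. Take $a\equiv1$ and define $U$ by $U(0)=0$ and
$$
(p-1)\int_0^{U'(x_1)}(|\xi|^q+|\xi|^s)\,d\xi=x_1.
$$
Then $t+U(x_1)$ solves \eqref{par}, and $|U'(x_1)|$ is comparable to $|x_1|^{1/(1+q)}$ near $0$. On the other hand, we have not tried to optimize the numbers $15$ and $2.01$.
\end{remark}

\section{Lower regularity for solutions}
\label{sec-lower}

We start from the classical estimate \cite{DiB83,Tol84}. There is $\beta_0(n,p)\in(0,1)$ such that a bounded weak solution to \eqref{ell} in $B_2$ satisfies
\begin{equation}
\label{DT}
\|u\|_{C^{1,\beta_0}(B_{3/2})}\leq C(n,p,\|u\|_{L^\infty(B_2)},\|f\|_{L^\infty(B_2)}).
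\end{equation}
It improves at once away from critical points.

\begin{lemma}
\label{lem-nondeg}
Let $u$ be a bounded weak solution to \eqref{ell} in $B_2$ with $u(0)=0$ and $|Du(0)|\geq\sigma>0$. For each $\gamma\in(0,1)$,
\begin{equation}
\label{altB}
|Du(0)|\leq C_1\quad\text{and}\quad|u(x)-Du(0)\cdot x|\leq C_1|x|^{1+\gamma}\quad\text{in }B_1,
\end{equation}
where $C_1$ depends on $n,p,\gamma,\sigma$ and on upper bounds for $|u|$ and $|f|$.
\end{lemma}

\begin{proof}
By \eqref{DT}, $|Du|\geq\sigma/2$ in a ball of controlled radius around $0$. In this ball $\Delta_p^Nu=|Du|^{2-p}f$ is a linear uniformly elliptic equation with H\"older continuous coefficients and bounded right-hand side. The $W^{2,m}$ estimates \cite[Theorem 9.11]{GT} and Morrey's embedding give \eqref{altB} in the concentric ball of half the radius. Outside that ball, \eqref{altB} follows from \eqref{DT}.
\end{proof}

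We shall use Bony's maximum principle \cite{Bony} in the following form. Let $F\in W^{2,m}$ for all $m<\infty$ near a local maximum point $X_0$, and let $M(X)$ be a bounded measurable field of positive semidefinite matrices. If $\tr(MD^2F)\geq g$ a.e. near $X_0$, and $g$ is continuous, then $g(X_0)\leq0$.

Under \eqref{large} we put
\begin{equation}
\label{beta}
\beta:=1-\frac n{p-1},\qquad\text{so that}\qquad 0<1-\beta\leq2\alpha_p\leq\frac12 .
\end{equation}

\begin{lemma}[Comparison with cones]
\label{lem-cone}
Assume \eqref{large}. Let $u\in\mathcal S_q(K,\Omega)$, $\overline{B_r(x_0)}\subset\Omega$, $\sigma>0$ and $Kr<(\beta\sigma)^{1+q}$. If $u\leq u(x_0)+\sigma r$ on $\partial B_r(x_0)$, then
$$
u(x)\leq u(x_0)+\sigma r^{1-\beta}|x-x_0|^\beta\quad\text{in }B_r(x_0).
$$
\end{lemma}

\begin{proof}
Let $\Gamma(x)=\sigma r^{1-\beta}|x-x_0|^\beta$. For $0<|x-x_0|<r$ we have $|D\Gamma|\geq\beta\sigma$ and
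$$
\Delta_p^N\Gamma=\big((p-1)(\beta-1)+n-1\big)\frac{|D\Gamma|}{|x-x_0|}\leq-\frac{\beta\sigma}r.
$$
If the assertion fails, $u-\Gamma$ has a local maximum at such a point, and there $Du=D\Gamma$. Bony's principle, with the coefficient matrix of $\Delta_p^Nu$, gives $-K(\beta\sigma)^{-q}+\beta\sigma/r\leq0$. This contradicts the assumption on $K$.
\end{proof}

The next lemma reduces \eqref{par} to an elliptic problem. It is proved in Section \ref{sec-time}.

\begin{lemma}[Lipschitz estimate in $t$]
\label{lem-time}
Let $p>2$, $0<q\leq s$, and assume \eqref{coef}. A bounded viscosity solution to \eqref{par} satisfies $|u(x,t)-u(x,t')|\leq C|t-t'|$ in $Q_{7/8}$, with $C$ depending only on the data.
\end{lemma}

\section{H\"older estimates on the spatial gradients}
\label{sec-grad}

In both ranges of $p$ we argue through an alternative between decay and nondegeneracy, as in \cite{ATU17,Tei14}. In the next lemma, $\mathcal C(K,\Omega)$ denotes either $\mathcal S_q(K,\Omega)$ or, with $q=p-2$, the set of weak solutions to \eqref{ell} in $\Omega$ with $|f|\leq K$. Both classes obey \eqref{scale}.

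\begin{lemma}
\label{lem-iter}
Let $0<\gamma<1$ and $\gamma\leq\frac1{1+q}$. Suppose there are $R\geq2$ and $K_1,C_1>0$ such that each $u\in\mathcal C(K_1,B_R)$ with
\begin{equation}
\label{norm}
u(0)=0,\qquad|u|\leq R^{1+\gamma}\quad\text{in }B_R
\end{equation}
satisfies either $|u|\leq1$ in $B_1$, or \eqref{altB}. Then \eqref{est} holds for all bounded $u\in\mathcal C(K,B_1)$, with $C$ depending on $q,\gamma,R,K_1,C_1$.
\end{lemma}

\begin{proof}
After division by $8\|u\|_{L^\infty(B_1)}+(K/K_1)^{1/(1+q)}$ we may assume $|u|\leq\frac18$ and $K\leq K_1$. Fix $x_0\in B_{1/2}$ and set
$$
r_j=\tfrac12R^{-j},\qquad u_j(x)=r_j^{-1-\gamma}\big(u(x_0+r_jx)-u(x_0)\big).
$$
By \eqref{scale}, the constant attached to $u_j$ is $Kr_j^{1-\gamma(1+q)}\leq K_1$. We have $|u_0|\leq1$ in $B_1$. Whenever $|u_{j-1}|\leq1$ in $B_1$, the function $u_j$ satisfies \eqref{norm}.

If $|u_j|\leq1$ in $B_1$ for all $j$, then $|u(x)-u(x_0)|\leq R^{1+\gamma}|x-x_0|^{1+\gamma}$ in $B_{1/2}(x_0)$, and $Du(x_0)=0$. Otherwise let $J$ be the first index for which the bound fails. The same growth estimate then holds for $r_J\leq|x-x_0|<\frac12$, and $u_J$ satisfies \eqref{altB}. In particular $|Du(x_0)|\leq C_1r_J^\gamma$. In both cases $|Du(x_0)|\leq C$ and
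$$
|u(x)-u(x_0)-Du(x_0)\cdot(x-x_0)|\leq C|x-x_0|^{1+\gamma}\quad\text{in }B_{1/2}(x_0).
$$
Let $x_0,x_1\in B_{1/2}$ with $d=|x_0-x_1|\leq\frac14$. The two corresponding affine functions differ by at most $Cd^{1+\gamma}$ in $B_d(x_0)$. Hence $|Du(x_0)-Du(x_1)|\leq Cd^\gamma$, and \eqref{est} follows.
\end{proof}

\subsection{The case that $p$ is large}

Throughout this subsection we assume \eqref{large}, and we set
\begin{equation}
\label{param}
\tau:=\frac1{100\log p},\qquad\delta:=10^{-4}\tau^7,\qquad K_0:=\frac1{4p^2}\Big(\frac{\tau^2}2\Big)^q.
\end{equation}
The following proposition is the heart of the paper. What matters is that $\delta$ is only a power of $1/\log p$. The proof is given in Section \ref{sec-flat}.

\begin{proposition}[Gradient estimate for flat solutions]
\label{prop-flat}
Let $u\in\mathcal S_q(K_0,B_1)$, and suppose that $|u(x)-e\cdot x|\leq\delta$ in $B_1$ for a unit vector $e$. Then $|Du-e|\leq\frac14$ in $B_{1/8}$.
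\end{proposition}

We next show that a solution which fails to decay is flat to this degree.

\begin{lemma}
\label{lem-dich}
There are $R=R(p)\geq2$ and $K_1=K_1(p,q)>0$ with the following property. Let $u\in\mathcal S_q(K_1,B_R)$ satisfy $u(0)=0$, $|u|\leq R^{1+\alpha_p}$ in $B_R$, and $\sup_{B_1}|u|>1$. Then $|Du-e|\leq\frac14$ in $B_2$ for some unit vector $e$.
\end{lemma}

\begin{proof}
In this proof $C$ denotes absolute constants. Put
$$
N=C_*/\delta,\qquad L=N^2,\qquad R=L^2,
$$
where the absolute constant $C_*\geq16$ is fixed at the end; the constants $C$ do not depend on it. The number $L$ is a constant multiple of $(\log p)^{14}$. Thus $3\alpha_p\log R\leq\frac1{2L}$ if $p_*$ is large, and \eqref{beta} gives
\begin{equation}
\label{nearone}
R^{\alpha_p+1-\beta}\leq1+\frac1L.
\end{equation}
We choose $K_1$ so that $K_1R<4^{-1-q}$ and $K_1N\leq K_0$. Then Lemma \ref{lem-cone} applies to $\pm u$ with any radius $r<R$ and any slope $\sigma\geq\frac12$.

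We first apply it in $B_{R-3L}$ with $\sigma=R^{1+\alpha_p}/(R-3L)$. By \eqref{nearone}, this gives $|u|\leq4L$ in $\overline{B_{2L}}$. Next we apply it in $B_{R-3L}(x)$, where $x\in\overline{B_{2L}}$, with $\sigma=(R^{1+\alpha_p}+4L)/(R-3L)$. Since $\sigma R^{1-\beta}\leq1+C/L$, we get
\begin{equation}
\label{coarse}
|u(x)-u(y)|\leq\Big(1+\frac CL\Big)|x-y|^\beta\leq|x-y|+C\quad\text{for }x,y\in\overline{B_{2L}}.
\end{equation}

Replacing $u$ by $-u$ if necessary, take $x_1\in B_1$ with $u(x_1)>1$. We claim that there are $x^+\in\partial B_L$ and $x^-\in\partial B_L(x_1)$ such that
$$
u(x^+)\geq L^\beta,\qquad u(x^-)\leq u(x_1)-L^\beta .
$$
Indeed, use Lemma \ref{lem-cone} with $\sigma=L^{\beta-1}$. If $x^+$ did not exist, it would give $u(x_1)\leq1$. If $x^-$ did not exist, it would give $-u(0)\leq-u(x_1)+1<0$. Both are false.

By \eqref{nearone} and \eqref{coarse}, $L^\beta\geq L-1$ and $u(x_1)\leq C$. Therefore $\pm u(x^\pm)\geq L-C$, and \eqref{coarse} yields $|x^+-x^-|\geq2L-C$. Since $|x^\pm|\leq L+1$, the parallelogram law gives $|x^++x^-|\leq C\sqrt L=CN$.

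Set $e=x^+/L$ and let $|x|\leq N$. From $|z|\leq(|z|^2+L^2)/(2L)$ we obtain
$$
|x-x^+|\leq L-e\cdot x+C,\qquad|x-x^-|\leq L-\frac{x\cdot x^-}L+C\leq L+e\cdot x+C.
$$
Together with \eqref{coarse}, this shows that
$$
e\cdot x-C\leq u(x^+)-|x-x^+|-C\leq u(x)\leq u(x^-)+|x-x^-|+C\leq e\cdot x+C .
$$
Now fix $C_*$ larger than these constants. The function $N^{-1}u(Nx)$ belongs to $\mathcal S_q(K_0,B_1)$ and differs from $e\cdot x$ by at most $\delta$. Proposition \ref{prop-flat} gives $|Du-e|\leq\frac14$ in $B_{N/8}\supset B_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}, and of Theorem \ref{thm1} for large $p$]
Take $R$ and $K_1$ from Lemma \ref{lem-dich}. Let $u\in\mathcal S_q(K_1,B_R)$ satisfy \eqref{norm} and $\sup_{B_1}|u|>1$. As $\gamma\leq\alpha_p$, that lemma gives $\frac34\leq|Du|\leq\frac54$ in $B_2$. Hence $u\in W^{2,m}_{\rm loc}(B_2)$ and $|\Delta_pu|\leq C(p,q)$ in $B_2$, so \eqref{altB} follows from Lemma \ref{lem-nondeg}. Lemma \ref{lem-iter} now proves \eqref{est}.

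For $p$-harmonic functions take $q=K=0$. For Theorem \ref{thm1} take $q=p-2$, and note that $\frac1{p-1}\leq\alpha_p$ by \eqref{large}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The first estimate is Lemma \ref{lem-time}. By the main theorem of \cite{FZ}, $Du$ is locally H\"older continuous in $Q_1$. Near any point of $\{Du\neq0\}$, the function $u$ is therefore a viscosity solution to a linear uniformly parabolic equation with H\"older continuous coefficients. By Schauder theory it is a classical solution there. On this set Lemma \ref{lem-time} gives
$$
|Du|^q|\Delta_p^Nu|\leq|\partial_tu|\leq C\quad\text{in }Q_{7/8}.
$$
Thus $u(\cdot,t)\in\mathcal S_q(C,B_{7/8})$ for $-\frac14<t<0$. Theorem \ref{thm2} and a covering argument bound $\|Du(\cdot,t)\|_{C^\gamma(B_{3/4})}$, and the bound extends to $t=0$ by continuity. Comparing $Du$ with difference quotients of step $r\leq\frac14$, we find
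$$
|Du(x,t)-Du(x,t')|\leq C\big(r^\gamma+r^{-1}|t-t'|\big)\quad\text{in }Q_{1/2}.
$$
It remains to choose $r=\frac14|t-t'|^{1/(1+\gamma)}$.
\end{proof}

\subsection{The case that $p$ is close to $2$}

Here we regard the equation as a perturbation of the Laplace equation, in the spirit of Cordes \cite{Cor56}. Since $\frac1{p-1}=1-(p-2)+O((p-2)^2)$, the loss in the exponent must be strictly smaller than $p-2$. We achieve this with Gaussian weights and the following elementary inequality.

\begin{lemma}
\label{lem-chaos}
Let $X$ be a standard Gaussian vector, let $S$ be a symmetric matrix with Frobenius norm $|S|$, and put $Y=\langle SX,X\rangle-\tr S$. Then $\mathbb EY^2=2|S|^2$ and $\mathbb E|Y|\leq0.95\sqrt2\,|S|$.
\end{lemma}

\begin{proof}
The identity follows by diagonalization. Normalize the eigenvalues so that $\sum\lambda_j^2=\frac12$. Then
$$
|\mathbb E\exp(i\pi Y)|=\prod_j(1+4\pi^2\lambda_j^2)^{-1/4}\leq(1+2\pi^2)^{-1/4}<\tfrac12 .
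$$
We also have $\cos\pi Y\leq-1+\frac{\pi^2}2(|Y|-1)^2$. Taking expectations gives $-\frac12\leq-1+\pi^2(1-\mathbb E|Y|)$. Hence $\mathbb E|Y|\leq1-\frac1{2\pi^2}<0.95$.
\end{proof}

\begin{lemma}
\label{lem-near2}
Let $\epsilon=p-2\in(0,0.01]$ and $\alpha=1-0.98\epsilon$. Then $\alpha>\frac1{p-1}$, and every bounded $p$-harmonic function in $B_1$ satisfies $\|Du\|_{C^\alpha(B_{1/4})}\leq C(n,p)\|u\|_{L^\infty(B_1)}$.
\end{lemma}

\begin{proof}
The first claim follows from $\alpha(1+\epsilon)=1+0.02\epsilon-0.98\epsilon^2>1$.

Assume $|u|\leq1$. It is known that $p$-harmonic functions belong to $W^{2,2}_{\rm loc}$ for $1<p<3$ \cite{MW88}. Let $\nu=Du/|Du|$ where $Du\neq0$, and let $\nu$ be a fixed unit vector elsewhere. Since $D^2u=0$ a.e. on $\{Du=0\}$, we have $\Delta u=-\epsilon\langle D^2u\,\nu,\nu\rangle$ a.e. Put $U=\chi u$, where $\chi\in C_c^\infty(B_{7/8})$ equals $1$ on $B_{3/4}$. Then
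$$
\Delta U=-\epsilon h+g,\qquad h:=\langle D^2U\nu,\nu\rangle,
$$
where $g$ vanishes outside $B_{7/8}\setminus B_{3/4}$ and $|g|\leq C$ by \eqref{DT}. The identity $\|D^2U\|_{L^2}=\|\Delta U\|_{L^2}$ now gives $\|D^2U\|_{L^2}\leq C$.

Fix $x_0\in B_{1/2}$ and $0<T\leq1$. Let $\mathbb E$ and $\|\cdot\|$ denote the mean and the $L^2$ norm for the Gaussian measure with center $x_0$ and covariance $TI$. Set
$$
\Theta(T)=\|DU-\mathbb EDU\|^2,\qquad\mathcal N=T^{-1}(x-x_0)\cdot D-\Delta .
$$
Let $U=\sum_{k\geq0}U_k$ be the Hermite expansion, so that $\mathcal NU_k=(k/T)U_k$, and put $W=\sum_{k\geq2}\mathcal NU_k$. We use $\frac d{dT}\mathbb E\varphi=\frac12\mathbb E\Delta\varphi$ and Gaussian integration by parts, first for smooth $U$ and then by approximation in $W^{2,2}$. This gives
\begin{equation}
\label{theta}
\Theta'(T)=\|D^2U\|^2+\mathbb E(W\Delta U).
\end{equation}

Put $S=\mathbb ED^2U$ and $\mu=\|D^2U-S\|$. Then $\|D^2U\|^2=|S|^2+\mu^2$ and $\mu^2=T^{-2}\sum_{k\geq3}k(k-1)\|U_k\|^2$. The function $Y=\mathcal NU_2$ is the one in Lemma \ref{lem-chaos}, with $X=(x-x_0)/\sqrt T$. Comparing coefficients for $k\geq3$, we obtain
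$$
\frac{\Theta(T)}T\leq|S|^2+\frac{\mu^2}2,\qquad\|W-Y\|\leq\sqrt{3/2}\,\mu .
$$
Let $c$ be the average of the largest and smallest eigenvalues of $S$. Then $|h-c|\leq|S|/\sqrt2+|D^2U-S|$. As $\mathbb EW=0$, Lemma \ref{lem-chaos} yields
\begin{align*}
\mathbb E(hW)&\leq\frac{|S|}{\sqrt2}\big(0.95\sqrt2\,|S|+\sqrt{3/2}\,\mu\big)+\mu\big(\sqrt2\,|S|+\sqrt{3/2}\,\mu\big)\\
&\leq0.95|S|^2+2.3|S|\mu+1.3\mu^2\leq0.98|S|^2+50\mu^2.
\end{align*}
Moreover $|\mathbb E(gW)|\leq\sqrt2\|g\|\|D^2U\|\leq C$, because $\|g\|$ is exponentially small in $1/T$ and $\|D^2U\|\leq CT^{-n/4}$. Hence \eqref{theta} gives
$$
\Theta'(T)\geq\alpha|S|^2+\tfrac12\mu^2-C\geq\alpha\,\Theta(T)/T-C .
$$
Integrating $(T^{-\alpha}\Theta)'\geq-CT^{-\alpha}$ over $(T,1)$, we get $\Theta(T)\leq CT^\alpha$. Thus the mean square oscillation of $Du$ on $B_r(x_0)$ is at most $C\Theta(r^2)\leq Cr^{2\alpha}$ for $r\leq\frac14$. Campanato's criterion completes the proof.
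\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} for $2<p\leq2.01$]
Let $\gamma=\frac1{p-1}$. By Lemma \ref{lem-near2}, a $p$-harmonic function with \eqref{norm} and $Du(0)=0$ satisfies $|u|\leq CR^{\gamma-\alpha}$ in $B_1$, provided $R\geq4$. Fix $R$ so large that this bound is at most $\frac12$.

We claim that there is $K_1>0$ such that every solution to \eqref{ell} with \eqref{norm}, $|f|\leq K_1$ and $|Du(0)|\leq K_1$ satisfies $|u|\leq1$ in $B_1$. Otherwise, by \eqref{DT}, a sequence of counterexamples with $K_1\to0$ has a limit in $C^1_{\rm loc}(B_R)$. This limit is $p$-harmonic and satisfies \eqref{norm}, $Du(0)=0$ and $\sup_{B_1}|u|\geq1$, which contradicts the choice of $R$.

If instead $|Du(0)|>K_1$, then \eqref{altB} holds by Lemma \ref{lem-nondeg}. The theorem therefore follows from Lemma \ref{lem-iter}.
\end{proof}

\section{The proof of Proposition \ref{prop-flat}}
\label{sec-flat}

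We keep \eqref{large} and \eqref{param}, and we increase $p_*$ whenever necessary. Let $u$ be as in Proposition \ref{prop-flat} and set
$$
w(x)=u(x)-e\cdot x,\qquad v(x)=u(x)-\tfrac12e\cdot x .
$$
Thus $|w|\leq\delta$. Apply Lemma \ref{lem-cone} to $\pm u$ with $r=\frac18$ and $\sigma=2$. Since $p^{3(1-\beta)}\leq2$ by \eqref{beta}, we obtain
\begin{equation}
\label{rough}
|v(x)-v(y)|,\ |w(x)-w(y)|\leq3|x-y|^\beta\leq6\max\{|x-y|,p^{-3}\}
\end{equation}
for $|x|\leq\frac34$ and $|x-y|\leq\frac18$.

Write $\nu_x=Du(x)/|Du(x)|$ and $M[\xi]=\langle M\xi,\xi\rangle$, and let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis. For an orthogonal matrix $P$ and a function $F(x,y)$, define
$$
\mathcal M_PF=\frac1{p-1}\sum_{i=1}^nD^2F[(\mathbf e_i,P\mathbf e_i)]+\frac{p-2}{p-1}D^2F[(\nu_x,\nu_y)]
$$
on the set where $Du(x)\neq0$ and $Du(y)\neq0$. This operator has bounded positive semidefinite coefficients, so Bony's principle applies to it. Almost everywhere on this set,
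\begin{equation}
\label{rules}
\begin{gathered}
|\mathcal M_P(u(x))|\leq K_0|Du(x)|^{-q},\qquad|\mathcal M_P(u(y))|\leq K_0|Du(y)|^{-q},\\
\mathcal M_P(w(x)^2)\geq2w(x)\mathcal M_P(u(x))+2(\nu_x\cdot Dw(x))^2,\\
\mathcal M_P(|x-x_0|^2)=\frac{2(n+p-2)}{p-1}\leq4,\\
\mathcal M_P(\phi(x-y))=\frac1{p-1}\sum_{i=1}^nD^2\phi[\mathbf e_i-P\mathbf e_i]+\frac{p-2}{p-1}D^2\phi[\nu_x-\nu_y].
\end{gathered}
\end{equation}

Given $x_0$, $r$ and $\phi$, we shall study the two-point function
\begin{equation}
\label{F}
F(x,y)=v(x)-v(y)-\phi(x-y)+\frac r{\tau\delta}w(x)^2-\frac{6r}{\tau^2}|x-x_0|^2 .
\end{equation}
The term containing $w^2$ is a weight of Bernstein type. Its size is negligible, since
\begin{equation}
\label{weight}
0\leq\frac r{\tau\delta}w^2\leq\frac{\tau^2r}2 .
\end{equation}
Its second derivatives, however, force the gradient at a maximum point to lie near a sphere.

\begin{lemma}
\label{lem-sphere}
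Let $p^{-2}\leq r\leq\tau^3/32$. Suppose that $F$ has a local maximum at $(\bar x,\bar y)\in B_1\times B_1$ with $|\bar x-x_0|\leq\tau$. Assume that $\phi$ is $C^2$ near $\bar z=\bar x-\bar y$, with $|D\phi(\bar z)|\leq1$ and operator norm $\|D^2\phi(\bar z)\|\leq1/(\tau^2r)$. Then
$$
\big|\,|D\phi(\bar z)|-\tfrac12\,\big|<\tau^2 .
$$
\end{lemma}

\begin{proof}
Set $\eta=Du(\bar x)$ and $\xi=Du(\bar y)$. The equation $DF=0$ reads
$$
\xi=\frac e2+D\phi(\bar z),\qquad\eta-\xi=-\frac{2r}{\tau\delta}w(\bar x)(\eta-e)+\frac{12r}{\tau^2}(\bar x-x_0).
$$
Hence $|\eta-\xi|\leq\frac{2r}\tau(\frac32+|\eta-\xi|)+\frac{12r}\tau$, and so
$$
|\eta-\xi|\leq\frac{16r}\tau\leq\frac{\tau^2}2,\qquad|\eta|\leq2 .
$$

Suppose the conclusion is false. Then $\xi$ and $\eta$ are both at distance at least $\tau^2/2$ from the sphere $\partial B_{1/2}(e/2)$. This sphere passes through the origin, so $|\xi|,|\eta|\geq\tau^2/2$. In particular $F\in W^{2,m}$ near $(\bar x,\bar y)$ for all $m<\infty$. Furthermore,
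$$
|\nu_{\bar x}\cdot Dw(\bar x)|=\frac{|\eta\cdot(\eta-e)|}{|\eta|}=\frac{\big||\eta-e/2|^2-\frac14\big|}{|\eta|}\geq\frac{\tau^2}{4|\eta|}
$$
and
$$
|\nu_{\bar x}-\nu_{\bar y}|\leq\frac{2|\eta-\xi|}{|\eta|}\leq\frac{32r}{\tau|\eta|}.
$$
We apply Bony's principle to $\mathcal M_IF$, using \eqref{rules} and $2r|w|/(\tau\delta)\leq1$. By \eqref{param} we get
\begin{align*}
0&\geq\frac{2r}{\tau\delta}\cdot\frac{\tau^4}{16|\eta|^2}-\frac1{\tau^2r}\cdot\frac{1024r^2}{\tau^2|\eta|^2}-\frac{24r}{\tau^2}-3K_0\Big(\frac2{\tau^2}\Big)^q\\
&=\frac{(1250-1024)r}{\tau^4|\eta|^2}-\frac{24r}{\tau^2}-\frac3{4p^2}.
\end{align*}
The last expression is positive, because $|\eta|\leq2$ and $r\geq p^{-2}$. This is a contradiction.
\end{proof}

We first use test functions whose gradient lies outside the sphere. The result is a finite difference form of the inequality of Evans-Smart \cite{ES11}.

\begin{lemma}
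\label{lem-outer}
For $x,y\in B_{1/2}$ we have $|v(x)-v(y)|\leq(\frac12+\tau^2)|x-y|+p^{-2}$.
\end{lemma}

\begin{proof}
Let $\phi(z)=(\frac12+\tau^2)|z|$ and $G(x,y)=v(x)-v(y)-\phi(x-y)$. For $\rho\leq\frac34$ let $m(\rho)$ be the maximum of $G$ over $\overline{B_\rho}\times\overline{B_{7/8}}$. By flatness,
\begin{equation}
\label{Gflat}
G(x,y)\leq2\delta-\tau^2|x-y|,
\end{equation}
so $m(\frac34)\leq2\delta$. We claim that, for $p^{-2}\leq r\leq2\delta$ and $\frac12\leq\rho\leq\frac34$,
\begin{equation}
\label{claim}
m(\rho)\leq r\quad\Longrightarrow\quad m(\rho-\tau)\leq r/2 .
\end{equation}

Suppose, to the contrary, that $G(x_0,y_0)>r/2$ with $|x_0|\leq\rho-\tau$ and $|y_0|\leq\frac78$. Let $(\bar x,\bar y)$ maximize \eqref{F} over $\overline{B_\tau(x_0)}\times\overline{B_{7/8}}$. By \eqref{weight},
$$
r\geq G(\bar x,\bar y)>\frac r4+\frac{6r}{\tau^2}|\bar x-x_0|^2 .
$$
Thus $|\bar x-x_0|<\tau$. By \eqref{Gflat}, $\bar z=\bar x-\bar y$ satisfies $|\bar z|\leq2\delta/\tau^2<\frac18$, so the maximum is interior. From \eqref{rough} and $6p^{-3}<r/4$ we get $|\bar z|\geq r/24$. Hence $\|D^2\phi(\bar z)\|\leq24/r\leq1/(\tau^2r)$. Since $|D\phi(\bar z)|=\frac12+\tau^2$, this contradicts Lemma \ref{lem-sphere}, and \eqref{claim} is proved.

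Starting from $\rho=\frac34$ and $r=2\delta$, at most $3\log p$ applications of \eqref{claim} bring $r$ below $p^{-2}$. Meanwhile the radius decreases by at most $3\tau\log p<\frac14$.
\end{proof}

Test functions whose gradient lies inside the sphere lead to the key inequality. Put
$$
\Omega_\rho(z)=\max_{|x|\leq\rho}\frac{w(x)-w(x-z)}{|z|}.
$$

\begin{lemma}
\label{lem-halving}
If $0<\rho\leq\frac13$ and $p^{-1}\leq|z|\leq100\delta$, then
$$
\Omega_\rho(z)\leq\Omega_{\rho+\tau}(2z)+5\tau .
$$
\end{lemma}

\begin{proof}
Fix $x_0\in\overline{B_\rho}$ and put $r=|z|/\tau$. Then $r\leq\tau^3/32$ and $p^{-2}\leq\tau^2r$. Let
$$
\phi(\zeta)=\big(\tfrac12-\tau^2\big)\big(|\zeta-z|^2+\tau^4r^2\big)^{1/2},
$$
so that $|D\phi|<\frac12-\tau^2$ and $\|D^2\phi\|\leq1/(\tau^2r)$. Let $(\bar x,\bar y)$ maximize \eqref{F} over the set
$$
\{(x,y):|x-x_0|\leq\tau,\ |x-y-z|\leq r\}.
$$
All points used below lie in $B_{1/2}$. On this set $|v(x)-v(y)|\leq r$ by Lemma \ref{lem-outer}. Hence $F(x_0,x_0-z)\geq-2r$, while $F\leq-4r$ where $|x-x_0|=\tau$. It follows that $|\bar x-x_0|<\tau$.

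By Lemma \ref{lem-sphere} the maximum cannot be interior. Therefore $b:=\bar x-\bar y-z$ has length exactly $r$. The inequality $F(x_0,x_0-z)\leq F(\bar x,\bar y)$ and \eqref{weight} now give
\begin{equation}
\label{push}
v(x_0)-v(x_0-z)\leq v(\bar x)-v(\bar y)-\frac r2+2\tau^2r .
\end{equation}

We split the increment on the right as
\begin{align*}
v(\bar x)-v(\bar y)&=\tfrac12\big[v(\bar x)-v(\bar x-2z)\big]\\
&\quad+\tfrac12\big[v(\bar x)-v(\bar y)\big]+\tfrac12\big[v(\bar x-2z)-v(\bar y)\big].
\end{align*}
The steps in the last two brackets are $b+z$ and $b-z$. Their lengths satisfy
$$
\tfrac12(|b+z|+|b-z|)\leq\sqrt{|b|^2+|z|^2}=r\sqrt{1+\tau^2}.
$$
By Lemma \ref{lem-outer}, the second line of the splitting is thus at most
$$
\big(\tfrac12+\tau^2\big)r\sqrt{1+\tau^2}+p^{-2}\leq\frac r2+3\tau^2r.
$$
The terms $r/2$ cancel in \eqref{push}, and we arrive at
$$
v(x_0)-v(x_0-z)\leq\tfrac12\big[v(\bar x)-v(\bar x-2z)\big]+5\tau|z| .
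$$
Since $v-w$ is linear, the same inequality holds for $w$. Dividing by $|z|$ and maximizing over $x_0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-flat}]
\textbf{Step 1.} Set $\ell=1/p$ and let $|z|=\ell$. Let $j\geq0$ be the first integer with $2^j\ell>100\delta$. Then $j\leq\log_2p$, so $j\tau\leq0.015$. Applying Lemma \ref{lem-halving} $j$ times and using $|w|\leq\delta$, we find
\begin{equation}
\label{descend}
\Omega_{1/4}(z)\leq\Omega_{1/4+j\tau}(2^jz)+5j\tau\leq\frac1{50}+0.075<\frac1{10}.
\end{equation}

\textbf{Step 2.} Below the scale $\ell$ we use the Ishii-Lions method. For $0\leq t\leq\ell$ let $\omega(t)=\frac14\big(t-\frac12\ell^{-1/2}t^{3/2}\big)$. Then
$$
\omega(\ell)=\frac\ell8,\qquad0<\omega'\leq\frac14,\qquad\omega''(t)=-\frac3{32}(t\ell)^{-1/2}.
$$
Fix $x_0\in B_{1/8}$ and consider
$$
G(x,y)=w(x)-w(y)-\omega(|x-y|)-400\ell|x-x_0|^2
$$
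on the set $\{|x-x_0|\leq\frac18,\ |x-y|\leq\ell\}$. We claim that $G\leq0$. This holds where $|x-y|=\ell$, by \eqref{descend}, and where $|x-x_0|=\frac18$, by \eqref{rough}.

Suppose that $G$ has a positive maximum at $(\bar x,\bar y)$. Then this point is interior and $t=|\bar x-\bar y|>0$. By \eqref{rough}, $400\ell|\bar x-x_0|^2\leq3t^\beta$. With $\hat z=(\bar x-\bar y)/t$ we have
$$
Du(\bar y)=e+\omega'(t)\hat z,\qquad Du(\bar x)=Du(\bar y)+800\ell(\bar x-x_0).
$$
Both gradients have length at least $\frac12$, and $|\nu_{\bar x}-\nu_{\bar y}|^2\leq C\ell t^\beta$ with $C$ absolute. The Hessian of $\omega(|\cdot|)$ at $\bar x-\bar y$ is at most $I/(4t)$. We apply Bony's principle to $\mathcal M_PG$, where $P=I-2\hat z\otimes\hat z$ is a reflection. By \eqref{rules},
\begin{align*}
0&\geq-\frac4{p-1}\omega''(t)-C\ell t^{\beta-1}-1600\ell-2^{1+q}K_0\\
&\geq\Big(\frac38-C\ell^{1/2}\Big)\Big(\frac\ell t\Big)^{1/2}-\frac1{p^2}.
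\end{align*}
In the second line we used $\beta\geq\frac12$ and $t\leq\ell$. The last expression is positive if $p_*$ is large, a contradiction.

Hence $G\leq0$. Taking $x=x_0$ gives $w(x_0)-w(y)\leq\frac14|x_0-y|$ for all $y$ near $x_0$, and so $|Dw(x_0)|\leq\frac14$.
\end{proof}

\section{Proof of the Lipschitz continuity in time}
\label{sec-time}

We adapt the Bernstein argument of Lee-Lian-Yun-Zhang \cite{LLYZ} to equation \eqref{par}. In this section $c$ and $C$ depend only on the data.

\begin{proof}[Proof of Lemma \ref{lem-time}]
We use the approximation constructed in \cite[Sections 3 and 4]{FZ}. There is $r_0>0$, depending on the data, with the following property. For each $(x_0,t_0)\in Q_{7/8}$, the solution is the uniform limit in $Q=(x_0,t_0)+Q_{r_0}$ of classical solutions to
\begin{gather*}
\partial_tu=a_{ij}(x,t,Du)u_{ij},\\
a_{ij}(x,t,\xi)=\big(V^q+a(x,t)V^s\big)\Big(\delta_{ij}+(p-2)\frac{\xi_i\xi_j}{V^2}\Big),
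\end{gather*}
where $V=(|\xi|^2+\varepsilon^2)^{1/2}$ and $\varepsilon\to0$. These solutions are defined in a larger cylinder and satisfy $|Du|\leq C$ in $Q$. It suffices to bound their time derivatives in $(x_0,t_0)+Q_{r_0/2}$ independently of $\varepsilon$.

Let $u$ be such a solution, and evaluate $V$ at $\xi=Du$. Since $a\in C^1$, difference quotients and the interior $L^m$ estimates give $u_t,u_k\in W^{2,1}_{m,\rm loc}$ for all $m<\infty$. Put
$$
\theta=\min\{q,1\},\qquad Z=V^q|D^2u|,\qquad E=V^{\theta-1}|D^2u|\,Z .
$$
Because $V\leq C$, $\theta\leq q$ and $q\leq s$, we have
$$
|u_t|\leq CZ,\qquad Z^2\leq CE,\qquad V^{q-1}|D^2u|\,Z\leq CE,
$$
as well as $cV^qI\leq(a_{ij})\leq CV^qI$.

Consider the linearized operator
$$
\mathcal L=a_{ij}\partial_{ij}+b_l\partial_l-\partial_t,\qquad b_l=u_{ij}\,\partial_{\xi_l}a_{ij},\qquad|b|\leq CV^{q-1}|D^2u|.
$$
Differentiating the equation gives $|\mathcal Lu_t|+|\mathcal Lu_k|\leq CZ$. The Hessian of $\xi\mapsto V^{1+\theta}$ is at least $\theta V^{\theta-1}I$. Therefore
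$$
\mathcal L(V^{1+\theta})\geq cE-CZ .
$$

Let $0\leq\chi\leq1$ be a smooth cutoff which vanishes near the parabolic boundary of $Q$ and equals $1$ in $(x_0,t_0)+Q_{r_0/2}$. For $M\geq1$, $\kappa>0$ and either choice of sign, set
$$
F=\pm\chi^2u_t+MV^{1+\theta}-\frac\kappa{t_0-t}.
$$
Since $|u_t\mathcal L(\chi^2)|\leq CZ+CE$, we have almost everywhere
\begin{equation}
\label{bern}
\mathcal LF\geq(cM-C)E-CMZ-CV^q\chi|Du_t| .
\end{equation}
Fix $M$ so that $cM-C\geq1$.

If $F$ attains its maximum at a point where $\chi=0$, then $F\leq C$. Otherwise the maximum is interior. There $DF=0$, which gives $\chi|Du_t|\leq C|u_t|+C|D^2u|/\chi$. The right-hand side of \eqref{bern} is continuous. By the parabolic version of Bony's principle \cite{Tso85}, it is nonpositive at the maximum point. Hence $Z^2\leq CE\leq CZ/\chi$ at that point, so $\chi|u_t|\leq C$, and again $F\leq C$. Letting $\kappa\to0$, we conclude that $\chi^2|u_t|\leq C$ in $Q$.
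\end{proof}

\end{document}
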